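# Every unital classifiable C\*-algebra is the crossed product of a free minimal action on a one-dimensional continuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every unital, simple, separable, nuclear, $\mathcal Z$-stable C\*-algebra satisfying the UCT is isomorphic to $C(X)\rtimes_r G$ for a free, minimal, amenable action of a countable group on a one-dimensional continuum. One elementary amenable group serves for all the stably finite algebras, and one further group serves for all the purely infinite ones. This settles Problem XLV of Schafhauser, Tikuisis and White.

## 1. Introduction

Call a C\*-algebra *classifiable* if it is unital, simple, separable, nuclear, $\mathcal Z$-stable and satisfies the UCT. Such an algebra either has a tracial state and is stably finite, or is a Kirchberg algebra. Problem XLV of [STW] asks when a classifiable algebra has the form $C(X)\rtimes_r G$, with $X$ compact and $G$ countable and discrete.

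### Previous results

Every classifiable algebra has a twisted groupoid model, by Li [Li]. It has an untwisted principal one, by Evington–Sibbel [ES] and Ivanov–Raad [IR]. For group actions much less was known.

- Crossed products by $\mathbb Z$ always have $K_1\neq0$. Deeley, Putnam and Strung determined their possible K-groups when $K^*(X)$ is finitely generated [DPS2].
- Particular families of unital Kirchberg algebras arise from actions on the Cantor set [ElS, Su]. Wu realised all stable UCT Kirchberg algebras on non-compact spaces [Wu]. Buss and Kranz realised the unital ones by partial actions [BK].
- Curda, Hua and Slutsky recently used acyclic groups to realise $\mathcal Z$ and $\mathcal O_\infty$. This settled the problem for strongly self-absorbing UCT algebras [CHS].

### The result

**Theorem.** *There are countable torsion-free groups $G_{\rm fin}$ and $G_{\rm inf}$, with $G_{\rm fin}$ elementary amenable, that have the following property. Let $A$ be classifiable. Put $G=G_{\rm fin}$ if $A$ has a tracial state, and $G=G_{\rm inf}$ otherwise. Then $G$ has a free, minimal, amenable action on a connected compact metrizable space $X$ of covering dimension one such that*
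$$A\cong C(X)\rtimes_r G .$$

In particular, every classifiable algebra has an untwisted C\*-diagonal whose spectrum is a one-dimensional continuum. The dimension cannot be lowered in general, because $\mathcal Z$ has no nontrivial projections. Two groups are needed, because a nuclear $C(X)\rtimes_rG$ has a tracial state exactly when $G$ is amenable.

### Method

The starting point is the idea of Kopsacheilis and Winter [KW]. They remove the $K_1$-obstruction of a $\mathbb Z$-action by enlarging $\mathbb Z$ to the rationally acyclic dihedral group. They kill the remaining unwanted K-theory with a further dynamical factor, and then recognise the algebra by classification.

We make this an iterative procedure. As in [CHS], we use integrally acyclic groups, so that no prime has to be inverted. There are three new steps.

1. A torus bundle encodes the whole invariant in a homology theory for actions, up to errors in positive degrees (Section 5).
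2. Extensions whose fibres resemble graphs make the space one-dimensional and leave errors only in degree one (Proposition 4.4).
3. Further torus bundles kill the errors in degree one (Proposition 4.5).

At each step we enlarge the group by an acyclic kernel. This restores minimality and removes all new invariant measures, without changing the homology.

### Conventions and quoted results

Groups are countable, and the spaces they act on are nonempty, compact and metrizable. Cohomology of spaces is integral Čech cohomology. A space is *acyclic* if it has the cohomology of a point. A group is *acyclic* if it has the integral homology of a point. "$\mathbb Z$-free" means free as an abelian group, and $\operatorname{pd}$ is projective dimension over the group ring. We write $\mathbb T=\mathbb R/\mathbb Z$ and $L\wr G=(\bigoplus_GL)\rtimes G$. The simplex of invariant probability measures is $M_G(X)$.

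Besides standard homological algebra and sheaf theory, we use the following results.

**(Q1)** Classifiable algebras are determined up to isomorphism by $K_0$, the class of the unit, $K_1$, the possibly empty trace simplex, and its pairing with $K_0$. See [CGSTW] and the references there.

**(Q2)** The crossed product of a free minimal amenable action is simple, nuclear and satisfies the UCT [AS, BO, Tu]. Its tracial states are exactly the traces $\tau_\mu$ induced by measures $\mu\in M_G(X)$.

**(Q3)** If a torsion-free group $G$ acts amenably on $X$, then the assembly map $K(C(X))_{hG}\to K(C(X)\rtimes_rG)$ is an equivalence. Its domain is the homotopy orbit spectrum of the K-theory spectrum. The map is natural in $X$ and extends the map induced by the inclusion of $C(X)$. This is Tu's theorem [Tu, CEO] in the Davis–Lück formulation [DL, Kr].

**(Q4)** There is a minimal, uniquely ergodic homeomorphism of an infinite acyclic space $\Omega_0$ whose crossed product contains $\mathcal Z$ unitally [DPS1].

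**(Q5)** A separable unital algebra with approximately central unital copies of $\mathcal Z$ is $\mathcal Z$-stable. Sequential inductive limits of separable $\mathcal Z$-stable algebras are $\mathcal Z$-stable [TW].

**(Q6)** Amenability of actions passes to subgroups, products, extensions of the space, and increasing unions of the group. If $N\lhd G$ acts amenably on a $G$-space $X$ and $G/N$ acts amenably on $Y$, then $G$ acts amenably on $X\times Y$. Borel approximately equivariant maps $X\to\operatorname{Prob}(G)$ suffice for amenability [BO, §§5.1–5.2].

**(Q7)** A group $G$ is acyclic if every finitely generated subgroup $G'$ admits conjugate homomorphisms $\psi_0,\psi_1:G'\to G$ with $[G',\psi_1(G')]=1$ and $\psi_0(g)=g\psi_1(g)$ [Va, Be].

## 2. Homology of an action

For a complex $C$ of $G$-modules put $h^j(C)=H^j(\mathbb Z\otimes^{\mathbf L}_{\mathbb ZG}C)$. For a $G$-space $X$, let $\mathbf C(X)$ be its Alexander–Spanier cochain complex, which represents $R\Gamma(X;\mathbb Z)$. Put
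$$h^j(X,G)=h^j(\mathbf C(X)),\qquad j\in\mathbb Z .$$
The truncations $\tau_{\le q}\mathbf C(X)$ give a convergent spectral sequence
$$H_p(G;H^q(X))\Rightarrow h^{q-p}(X,G).$$
In particular, if $\dim X\le1$, then $h^j(X,G)=0$ for $j\ge2$, and $h^1(X,G)$ is the group of coinvariants $H^1(X)_G$.

A *morphism* $(X',G')\to(X,G)$ consists of an inclusion $G\le G'$ and a $G$-equivariant continuous surjection $X'\to X$. It induces a map $h^*(X,G)\to h^*(X',G')$. For a sequence of morphisms, continuity of Čech cohomology and of the bar complex gives
$$h^*\big(\varprojlim X_n,\textstyle\bigcup G_n\big)=\varinjlim h^*(X_n,G_n).\tag{2.1}$$

The constant function $1$ defines a class $[1]\in h^0(X,G)$. The sheaf of continuous real functions is soft, so there is a natural map $\mathbf C(X)\to C(X,\mathbb R)$ in the derived category of $G$-modules. Integration against $\mu\in M_G(X)$ then gives a homomorphism
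$$r_\mu:h^0(X,G)\to\mathbb R .$$
Both $[1]$ and $r_\mu$ are natural for morphisms. The exponential sequence of sheaves identifies
$$\tau_{\le1}\mathbf C(X)\simeq[\,C(X,\mathbb R)\to C(X,\mathbb T)\,],\tag{2.2}$$
where the right side lies in degrees $0$ and $1$. On this complex, the map to $C(X,\mathbb R)$ is the projection.

Call a map of graded abelian groups *tame* if it is bijective in degrees $\le0$, and injective with $\mathbb Z$-free cokernel in degree $1$. Finite and countably infinite composites of tame maps are tame. A map of complexes is tame on cohomology if its cone has $H^j=0$ for $j\le0$ and $\mathbb Z$-free $H^1$.

**Lemma 2.1.** *If $\operatorname{pd}H^q(X)\le1$ for all $q\ge2$, then $h^*(\tau_{\le1}\mathbf C(X))\to h^*(X,G)$ is tame.*

*Proof.* By the spectral sequence, the cone has $h^j=0$ for $j\le0$ and $h^1=H_1(G;H^2(X))$. The latter group embeds in the coinvariants of a projective module, so it is $\mathbb Z$-free. ∎

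**Lemma 2.2.** *Let $G$ be torsion-free, and let $\Gamma\le G$ have cohomological dimension at most $d$. Let $N=\bigoplus_SN_S$ be a $\mathbb Z$-free $G$-module, where $S$ ranges over the nonempty finite subsets of $G/\Gamma$ and $gN_S=N_{gS}$. Then $\operatorname{pd}N\le d$.*

*Proof.* The stabiliser $G_S$ has a finite-index subgroup conjugate into $\Gamma$. By Serre's theorem [Br, VIII.3.1], $G_S$ has cohomological dimension at most $d$. Tensoring a projective resolution of $\mathbb Z$ with $N_S$ shows that $N_S$ has projective dimension at most $d$ over $G_S$. Finally, $N$ is a direct sum of modules induced from the $N_S$. ∎

**Proposition 2.3.** *Let a torsion-free group $G$ act amenably on $X$. Suppose that $\dim X\le1$ and $h^j(X,G)=0$ for $j<0$. Then*
$$K_i(C(X)\rtimes_rG)\cong h^i(X,G),\qquad i=0,1.$$
*The isomorphism takes the class of the unit to $[1]$, and identifies $(\tau_\mu)_*$ with $r_\mu$ for every $\mu\in M_G(X)$.*

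*Proof.* For a spectrum $E$, let $E^X$ be the Čech cohomology spectrum, that is, the global sections of the constant sheaf $E$. Then $KU^X=K(C(X))$ and $\pi_{-j}\big((H\mathbb Z^X)_{hG}\big)=h^j(X,G)$.

The space $X$ is an inverse limit of finite graphs. So if $E$ has homotopy in degrees $[a,b]$, then $E^X$ has homotopy in degrees $[a-1,b]$. Hence $((\tau_{\ge2}KU)^X)_{hG}$ has homotopy only in degrees $\ge1$. It also follows that
$$(\tau_{\le-2}KU)^X=\varinjlim_n(\tau_{[-2n,-2]}KU)^X .$$
By hypothesis, the layer $\Sigma^{2n}H\mathbb Z$ contributes to the homotopy orbits only in degrees $2n$ and $2n-1$. So $((\tau_{\le-2}KU)^X)_{hG}$ has homotopy only in degrees $\le-2$. Therefore both maps
$$(KU^X)_{hG}\longleftarrow(ku^X)_{hG}\longrightarrow(H\mathbb Z^X)_{hG}$$
are bijective on $\pi_0$ and $\pi_{-1}$. They preserve the class of $1$. Now (Q3) gives the isomorphisms.

Suppose that $\mu\in M_G(X)$. Then $G$ is amenable. Choose a surjection $q$ from the Cantor set onto $X$, and put
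$$X'=\{(x,(c_g)_{g\in G}):q(c_g)=g^{-1}x\}.$$
This is a zero-dimensional $G$-space over $X$. By amenability, $\mu$ lifts to some $\mu'\in M_G(X')$. The spectrum $ku^{X'}$ is connective, so $\pi_0((ku^{X'})_{hG})=C(X',\mathbb Z)_G$. On this group both $\tau_{\mu'}$ and $r_{\mu'}$ are given by integration. By naturality, $\tau_\mu$ and $r_\mu$ agree on $\pi_0((ku^X)_{hG})$. ∎

## 3. Actions on acyclic spaces

We repeatedly use an elementary fact.

**(∗)** If a group acts on $W$ with a unique invariant probability measure $\nu$, and acts trivially on $W'$, then every invariant probability measure on $W\times W'$ has the form $\nu\otimes\mu'$.

### Making the group acyclic

Starting from the system (Q4), an action as in the next lemma was obtained in [CHS]. We also need other starting systems, so we give a proof.

**Lemma 3.1.** *Let a nontrivial torsion-free group $\Lambda$ act freely, minimally and amenably on an acyclic space $W$. Then there is a morphism $(W^+,\Lambda^+)\to(W,\Lambda)$ from an action with the same properties, such that $\Lambda^+$ is acyclic and contains $\Lambda\times\mathbb Z^2$. The construction preserves unique ergodicity and elementary amenability.*

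*Proof.* Put $(W_0,\Lambda_0)=(W,\Lambda)$. Let $B_n$ be the group of sequences $\mathbb Z\to\Lambda_n$ that are trivial near $-\infty$ and constant near $+\infty$. Put
$$\Lambda_{n+1}=B_n\rtimes\mathbb Z,\qquad W_{n+1}=W_n^{\mathbb Z}\times\Omega_0 .$$
Here $B_n$ acts coordinatewise on $W_n^{\mathbb Z}$ and trivially on $\Omega_0$. The group $\mathbb Z$ acts by the shift on sequences and by (Q4) on $\Omega_0$.

This action is free. The subgroup $\bigoplus_{\mathbb Z}\Lambda_n$ acts minimally on every fibre over $\Omega_0$, so the action is minimal. By (∗), it is uniquely ergodic if $W_n$ is. The group $B_n$ is an increasing union of finite powers of $\Lambda_n$. Each of these acts by the product action on a finite set of coordinates. So the action is amenable by (Q6), and $\Lambda_{n+1}$ is elementary amenable if $\Lambda_n$ is.

The zeroth coordinate defines a morphism $(W_{n+1},\Lambda_{n+1})\to(W_n,\Lambda_n)$. Let $(W^+,\Lambda^+)$ be the limit. It retains all these properties. The space $W^+$ is acyclic, the group $\Lambda^+$ is torsion-free, and $\Lambda\times\mathbb Z^2\le\Lambda^3\le\Lambda_1$.

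For $g\in\Lambda_n$ and $i=0,1$, let $\psi_i(g)\in B_n$ equal $g$ on $[i,\infty)$ and $1$ elsewhere. The shift conjugates $\psi_0$ to $\psi_1$. So $\Lambda^+$ is acyclic by (Q7). ∎

Apply the lemma to $(\Omega_0,\mathbb Z)$, and call the result $(\Omega,\Pi)$. Let $\nu$ be its unique invariant measure, and put
$$L=\bigoplus_{\mathbb N}\Pi .$$
The group $L$ is torsion-free, elementary amenable and acyclic. This notation is fixed from now on.

We also fix a continuous map $\theta:\Omega\to[0,1]$ that sends $\nu$ to Lebesgue measure. To obtain it, take continuous functions $f_n:\Omega\to[0,1]$ that separate points. The measure $\nu$ has no atoms. By Fubini's theorem, $\sum2^{-n}t_nf_n$ has a nonatomic law for almost every $(t_n)\in[0,1]^{\mathbb N}$. Compose one such function with its distribution function. Note that $\theta$ is onto.

Call a $\Pi$-space *split* if it is isomorphic to $\Omega\times W$ with the trivial action on $W$. Since $\Omega$ is acyclic, $\Pi$ acts trivially on the cohomology of a split space.

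### A base without invariant measures

**Lemma 3.2.** *Some torsion-free acyclic group containing $\mathbb F_2\times\mathbb Z^2$ acts freely, minimally and amenably on an acyclic space.*

*Proof.* Let $\Sigma$ be the fundamental group of a closed hyperbolic surface of genus two. Lift the stable lamination of a pseudo-Anosov map to the Klein disc. Partition the closed disc into

- the closures of the complementary ideal polygons,
- the closures of the leaves that are not sides of these polygons, and
- the remaining points of the boundary circle.

This is the standard upper semicontinuous decomposition associated with the lamination [CB, CT]. It is $\Sigma$-invariant. Each piece is convex and meets the circle in a nonempty finite set.

The quotient $Q$ is acyclic by the Vietoris–Begle theorem. It is a finite-to-one factor of the boundary action, which is minimal and amenable. So $Q$ is minimal. Averaging approximately equivariant maps $S^1\to\operatorname{Prob}(\Sigma)$ over the finite fibres gives Borel approximately equivariant maps on $Q$. Thus the action on $Q$ is amenable.

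We claim that homomorphisms $\Sigma\to\Pi$ separate points. Since $\Sigma$ is residually free [Ba], it suffices to treat a nontrivial reduced word $w$ in a free group. We show by induction on its length that $w$ survives in some stage $\Lambda_n$ of $\Pi$.

Choose a letter $t$ of $w$. If its exponent sum is nonzero, map to $\Lambda_0=\mathbb Z$. Otherwise $w$ is a shorter word $w'$ in the free generators $x_k=t^kxt^{-k}$, where $x\ne t$. Choose a homomorphism $\phi$ to some $\Lambda_n$ with $\phi(w')\neq1$, trivial on the generators not occurring in $w'$. Send $x$ to $(\phi(x_k))_k\in B_n$, and send $t$ to the left shift. The image of $w$ has zeroth entry $\phi(w')$. This proves the claim.

Choose $\phi_n:\Sigma\to\Pi$ so that each nontrivial element survives for infinitely many $n$. Let $\Sigma$ act on the $n$th factor of $\Omega^{\mathbb N}$ through $\phi_n$, and on the $n$th summand of $L$ by the corresponding conjugation. Then the torsion-free group $L\rtimes\Sigma$ acts on $Q\times\Omega^{\mathbb N}$.

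This action is free, because elements of $L$ have finite support. It is minimal, because $L$ is minimal on every fibre over $Q$. It is amenable by (Q6). Now apply Lemma 3.1, noting that $\mathbb F_2\le\Sigma$. ∎

### Chain spaces

The next construction is a dynamical form of the averaging used to prescribe the traces of an inductive limit, as in [Th].

Let $T_1,T_2,\dots$ be spaces and let $\Phi_n:T_{n+1}\times[0,1]\to T_n$ be continuous. Their *chain space* is
$$\widetilde T=\Big\{(y_n,z_n)_n\in\prod_n(T_n\times\Omega):\ y_n=\Phi_n(y_{n+1},\theta(z_n))\Big\}=\varprojlim\,(\Omega^{n-1}\times T_n).$$
A point is determined by its tail $(y_k,z_k)_{k>n}$ together with arbitrary $z_1,\dots,z_n\in\Omega$. Let the first $n$ summands of $L$ act on $z_1,\dots,z_n$ and fix this tail. These rules are consistent as $n$ varies. They define a free action of $L$ with the following properties.

- **(C1)** The action of each summand is split.
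- **(C2)** The orbit closure of a point contains every point that shares a tail with it.
- **(C3)** Invariant probability measures correspond to sequences $\mu_n\in\operatorname{Prob}(T_n)$ with $\mu_n=(\Phi_n)_*(\mu_{n+1}\otimes\mathrm{Leb})$. The marginal on $\Omega^{n-1}\times T_n$ is $\nu^{n-1}\otimes\mu_n$.

Here (C2) follows from minimality of $\Omega$, and (C3) follows from (∗).

**Lemma 3.3.** *For every nonempty metrizable Choquet simplex $\Delta$, the group $L$ acts freely and minimally on an acyclic space $X_0$ with $M_L(X_0)\cong\Delta$.*

*Proof.* The simplex $\Delta$ is the trace simplex of a simple unital AF algebra [Bl]. So $\Delta=\varprojlim(\Delta_n,A_n)$, where the $\Delta_n$ are finite-dimensional simplices and $A_n$ maps $\Delta_{n+1}$ affinely into the relative interior of $\Delta_n$.

Choose a path $[0,1]\to\Delta_n$ through all the vertices. Integration along it gives an affine map $R_n:\operatorname{Prob}[0,1]\to\Delta_n$. Every interior point of $\Delta_n$ is the image of a measure of full support: take a small multiple of Lebesgue measure plus suitable atoms. So there is an affine map $S_n:\Delta_{n+1}\to\operatorname{Prob}[0,1]$ with $R_nS_n=A_n$, all of whose values have full support.

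Put $T_n=[0,1]$. Let $\Phi_n(y,\cdot)$ be the quantile function of $S_nR_{n+1}(\delta_y)$. Full support implies that $\Phi_n$ is jointly continuous and that each $\Phi_n(y,\cdot)$ is onto.

The chain space $X_0$ is an inverse limit of acyclic spaces, so it is acyclic. It is minimal by (C2) and the surjectivity just noted. By (C3),
$$M_L(X_0)=\varprojlim(\operatorname{Prob}[0,1],S_nR_{n+1})\cong\varprojlim(\Delta_n,R_nS_n)=\Delta.\qquad∎$$

## 4. Extensions

A *system* $(X,G)$ is a free, minimal, amenable action of a torsion-free group on a connected space with $\mathbb Z$-free $H^1(X)$.

An *extension* is a morphism of systems $(X',G')\to(X,G)$ such that

- $M_{G'}(X')\to M_G(X)$ is bijective, and
- $H^1(X)\to H^1(X')$ is injective with $\mathbb Z$-free cokernel.

The limit of a sequence of extensions is a system, and it is an extension of every term.

**Lemma 4.1.** *Let $(X,G)$ be a system, and let $N$ be a direct sum of copies of $\Pi$. Let $G'=N\rtimes G$ act on $X'$. Let $\pi:X'\to X$ be a $G$-equivariant, $N$-invariant continuous surjection with connected fibres. Assume that*

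1. *$N$ acts freely, minimally and uniquely ergodically on every fibre;*
2. *the action of each summand of $N$ on $X'$ is split;*
3. *$H^1(X)\to H^1(X')$ is injective with $\mathbb Z$-free cokernel.*

*Then $(X',G')\to(X,G)$ is an extension, and $h^*(X',G)\to h^*(X',G')$ is bijective.*

*Proof.* The space $X'$ is connected. An element of $G'$ that fixes a point has trivial image in $G$, so it is trivial by (1). A closed invariant set is a union of fibres, so the action is minimal. It is amenable by (Q6).

A measure $\mu\in M_G(X)$ has an $N$-invariant lift, since $N$ is amenable. This lift is unique, by disintegration and (1). Uniqueness makes it $G$-invariant. So $M_{G'}(X')\to M_G(X)$ is bijective.

The group $N$ is acyclic, and by (2) it acts trivially on $H^*(X')$. By the Hochschild–Serre spectral sequence, $H_p(G;H^q(X'))\to H_p(G';H^q(X'))$ is bijective for all $p,q$. The last assertion follows. ∎

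### Torus bundles

Let $M$ be a countable $\mathbb Z$-free $G$-module, and put $\widehat M=\operatorname{Hom}(M,\mathbb T)$. A *torus bundle with module $M$* is a $G$-map $U\to X$ that is a principal $\widehat M$-bundle, satisfies $g(u+\omega)=gu+g\omega$, and has a continuous section. The section need not be equivariant. Thus $U\cong X\times\widehat M$ as a space.

The following skew product is in the spirit of Glasner and Weiss [GW].

**Lemma 4.2.** *Let $U$ be a torus bundle over a system $(X,G)$. There is an extension $(X',L\wr G)\to(X,G)$ that factors through $(U,G)$ and for which $h^*(U,G)\to h^*(X',L\wr G)$ is bijective.*

*Proof.* A basis of $M$ identifies $\widehat M$ with a product of circles. Define $\gamma_n:\Omega\to\widehat M$ by placing $\theta(z)\bmod\mathbb Z$ in one coordinate and $0$ in the others. Arrange that each coordinate is used for infinitely many $n$. If $M=0$, put $\gamma_n=0$.

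Let $X'=U\times\Omega^{G\times\mathbb N}$. Let $k\in G$ act by $k(u,z)=(ku,(z_{k^{-1}g,n})_{g,n})$. An element $h$ of the $(g,n)$th summand of $N=\bigoplus_{G\times\mathbb N}\Pi$ replaces $z_{g,n}$ by $hz_{g,n}$, and replaces $u$ by
$$u+g\gamma_n(hz_{g,n})-g\gamma_n(z_{g,n}).$$
The summands commute, and $k$ conjugates the $(g,n)$th summand to the $(kg,n)$th. So $L\wr G$ acts. The coordinate change $u\mapsto u-g\gamma_n(z_{g,n})$ shows that the action of each summand is split.

Let $\mu$ be an $N$-invariant probability measure on a fibre $\widehat M\times\Omega^{G\times\mathbb N}$. By (∗), its second marginal is the product measure. Let $0\neq m\in M$, and let $f$ be a continuous function of finitely many coordinates of $z$. Choose $n$ such that $f$ does not involve $z_{1,n}$ and $\langle m,\gamma_n(\cdot)\rangle=l\theta(\cdot)$ for some integer $l\ne0$.

By (∗), $z_{1,n}$ is independent of the family consisting of $\omega-\gamma_n(z_{1,n})$ and the other coordinates of $z$. Since $\int e^{2\pi il\theta}d\nu=0$, we obtain
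$$\int e^{2\pi i\langle m,\omega\rangle}f(z)\,d\mu=0 .$$
Hence $\mu=\mathrm{Haar}\otimes\nu^{G\times\mathbb N}$. This measure has full support and $N$ is amenable, so the fibre is also minimal.

Finally, $X'\to U$ is a cohomology isomorphism, and $H^1(U)\cong H^1(X)\oplus M$ as an abelian group. Lemma 4.1 now applies. ∎

### Reduction to dimension one

**Lemma 4.3.** *Let $X$ be a compact metric space and let $\varepsilon>0$. There is a chain space $\widetilde T$, built from spaces and maps over $X$, whose projection $\pi:\widetilde T\to X$ has the following properties.*

1. *$L$ acts minimally and uniquely ergodically on every fibre.*
2. *Every fibre has the cohomology of a nonempty finite connected graph.*
3. *There is a continuous map $\xi$ from $\widetilde T$ to a finite graph such that $\xi(p)=\xi(p')$ implies $d(\pi p,\pi p')<\varepsilon$.*

*Proof.* **Step 1: a continuous family of graphs.** Choose continuous functions $\lambda_1,\dots,\lambda_a:X\to[0,2]$ with $\max_i\lambda_i=2$ everywhere, such that each set $\{\lambda_i>0\}$ has diameter less than $\varepsilon$. Let $e_1,\dots,e_a$ be the standard basis of $\mathbb R^a$. Put
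$$Y_x=\{(1-s)e_i+se_j:\ 1\le i,j\le a,\ \ 0\le s\le\min(\lambda_i(x)-1,\lambda_j(x))\}.$$
This is a finite graph in the $1$-skeleton of the standard simplex.

Choose $k$ with $\lambda_k(x)=2$. Then $Y_x$ contains the whole edge $[e_k,e_i]$ whenever $\lambda_i(x)\ge1$. So $Y_x$ is connected. Moreover, each of its points has a description as above with $\lambda_i(x)>1$. This shows that $x\mapsto Y_x$ is lower semicontinuous. Its graph is closed, so it is continuous for the Hausdorff metric.

If $y\in Y_x$ has positive $i$th coordinate, then $\lambda_i(x)>0$. Therefore
$$Y_x\cap Y_{x'}\ne\emptyset\quad\Longrightarrow\quad d(x,x')<\varepsilon .\tag{4.1}$$
For $\delta>0$ put $T(\delta)=\{(x,y)\in X\times\mathbb R^a:\operatorname{dist}(y,Y_x)\le\delta\}$.

**Step 2: a homotopy that merges points.** Let $0<\delta<1$. We construct a map $\Phi:T(\delta/5)\times[0,1]\to T(\delta)$ over $X$, with $\Phi(\cdot,0)$ the inclusion. For all $p,p'$ over the same point $x$, it will satisfy:

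- (a) $\Phi(p,t)=\Phi(p',t)$ outside a set of $t$ of measure at most $\delta$;
- (b) $\Phi(p,[0,1])$ is $2\delta$-dense in the fibre $T(\delta)_x$.

Choose $0<\kappa<\delta/5$ such that $Y_x$ and $Y_{x'}$ have Hausdorff distance at most $\delta/5$ whenever $d(x,x')<\kappa$. Let $B\subset\mathbb R^a$ be a closed ball containing every fibre of $T(\delta)$.

We use the following standard families of small sets. In a compact metric space, take a $\kappa/4$-net $c_1,\dots,c_l$ and radii $\kappa/4<r_1<\dots<r_{m+1}<\kappa/2$. For $1\le k\le m$, the $k$th family consists of the nonempty sets among
$$\{x:\ d(x,c_i)\le r_k,\ \ d(x,c_j)\ge r_{k+1}\text{ for all }j<i\},\qquad 1\le i\le l .$$
These sets are closed and pairwise disjoint, and have diameter less than $\kappa$. A point $x$ is missed by the $k$th family only if some $d(x,c_j)$ lies in $(r_k,r_{k+1})$. This happens for at most $l$ values of $k$.

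Take such families $\mathcal V_k$ in $X$ and $\mathcal W_k$ in $B$. Let $l$ bound the sizes of both nets, and take $m$ so large that $3l/m\le\delta/2$.

Fix $k$. For $V\in\mathcal V_k$ choose $x_V\in V$ and $b_V\in Y_{x_V}$. Let $O_V$ be the open $4\delta/5$-neighbourhood of $Y_{x_V}$, which is path connected. For each box $V\times W$ that meets $T(\delta/5)$, where $W\in\mathcal W_k$, make the following choices.

- Let $w$ be the second coordinate of a point of $(V\times W)\cap T(\delta/5)$. Then $\operatorname{dist}(w,Y_{x_V})\le2\delta/5$.
- Let $\alpha$ be a path in $O_V$ from $w$ to $b_V$ that passes through every point of $Y_{x_V}$.
- Let $\beta:X\times B\to[0,1]$ be continuous and equal to $1$ on $V\times W$.

We require the supports of the functions $\beta$ to be pairwise disjoint, with both projections of diameter less than $\kappa$.

For $(x,y)\in\operatorname{supp}\beta$, let $\alpha_y:[0,1]\to\mathbb R^a$ be the straight segment from $y$ to $w$ followed by $\alpha$. This path lies in $O_V$, and $\{x\}\times O_V\subset T(\delta)$. Define
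$$\Phi^k((x,y),t)=\big(x,\alpha_y(t\beta(x,y))\big)$$
on the supports, and $\Phi^k((x,y),t)=(x,y)$ elsewhere. This is a homotopy over $X$ that starts at the inclusion.

Let $\Phi$ run through each $\Phi^k$ forwards and then backwards, pausing at $\Phi^k(\cdot,1)$ for time $(1-\delta/2)/m$. Consider $p=(x,y)$ and $p'=(x,y')$. For all but at most $3l$ values of $k$, both points lie in boxes with the same first factor $V$. For such $k$, the map $\Phi^k(\cdot,1)$ sends both to $(x,b_V)$. This proves (a), since $(1-\delta/2)^2\ge1-\delta$. For such $k$, the path of $p$ also covers $\{x\}\times Y_{x_V}$. This proves (b).

**Step 3: the chain space.** Fix a retraction of a neighbourhood of the $1$-skeleton onto the $1$-skeleton. For small $\delta_1$ it defines a map from $T(\delta_1)$ to that graph. By (4.1) and compactness, we can take $\delta_1$ so small that points with the same image have $X$-coordinates less than $\varepsilon$ apart.

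Choose $\delta_{n+1}\le\delta_n/5$ recursively. Put $T_n=T(\delta_n)$, and let $\Phi_n$ be the restriction of the map of Step 2 for $\delta_n$. By uniform continuity we can take $\delta_n$ small enough for the following to hold: if $y_n$ moves by at most $2\delta_n$ within its fibre, and $z_1,\dots,z_{n-1}$ stay fixed, then each of $y_1,\dots,y_{n-1}$ moves by at most $1/n$.

Let $\widetilde T$ be the chain space. The coordinate $y_1$ gives (3). The fibre $\widetilde T_x$ is the chain space of the fibres $(T_n)_x$. Since $\Omega$ is acyclic and each $\Phi_n$ starts at the inclusion,
$$H^*(\widetilde T_x)=\varinjlim H^*((T_n)_x)=H^*(Y_x).$$
This gives (2).

Let $p,p'\in\widetilde T_x$. By (C2) and (b), the orbit closure of $p$ contains a point with the same $z_1,\dots,z_{n-1}$ as $p'$, and with $y_n$ within $2\delta_n$ of that of $p'$. These points converge to $p'$ as $n\to\infty$. So the fibre is minimal.

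Consider two invariant probability measures on the fibre. By (C3) and (a), their marginals on $\Omega^{n-1}\times(T_n)_x$ differ by at most $\delta_n$ on every Borel set. Letting $n\to\infty$ shows that the measures agree. ∎

Write $\mathcal W(G)$ for the union of the groups $G\le L\wr G\le L\wr(L\wr G)\le\cdots$.

**Proposition 4.4.** *Every system $(X,G)$ has an extension $(X',\mathcal W(G))$ that is tame on $h^*$ and has $\dim X'\le1$.*

*Proof.* Fix $\varepsilon>0$ and take $\pi:\widetilde T\to X$ from Lemma 4.3. Put
$$X_\varepsilon=\{(x,(p_g)_{g})\in X\times\widetilde T^{G}:\ \pi(p_g)=g^{-1}x\text{ for all }g\}.$$
Let $k\in G$ act by $k(x,(p_g))=(kx,(p_{k^{-1}g}))$, and let the $g$th copy of $L$ act on $p_g$. This is an action of $L\wr G$. The projection $\varpi:X_\varepsilon\to X$ has the connected fibres $\prod_g\widetilde T_{g^{-1}x}$. Hypotheses (1) and (2) of Lemma 4.1 follow from Lemma 4.3, (∗) and (C1).

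Let $\mathcal R=R^1\pi_*\mathbb Z$. Its stalks are finitely generated free groups. The group $H^0(X;\mathcal R)$ embeds in the product of the stalks. It is countable, by the exact sequence
$$H^1(\widetilde T)\to H^0(X;\mathcal R)\to H^2(X).$$
Countable subgroups of products of copies of $\mathbb Z$ are free [Sp]. So $H^0(X;\mathcal R)$ is $\mathbb Z$-free.

Let $\mathcal R_g$ be the translate of $\mathcal R$ by $g$. We have $\varpi_*\mathbb Z=\mathbb Z$. For $q\ge1$, cup products give an isomorphism
$$R^q\varpi_*\mathbb Z\cong\bigoplus_{S\subset G,\ |S|=q}\ \bigotimes_{g\in S}\mathcal R_g .$$
Indeed, on stalks this is proper base change and the Künneth formula. The group $G$ permutes these summands freely, because it is torsion-free. Sheaf cohomology on $X$ commutes with direct sums. Hence
$$H^i(X;R^q\varpi_*\mathbb Z)\cong\mathbb ZG\otimes A^{i,q}\qquad(q\ge1)$$
for abelian groups $A^{i,q}$, where $A^{0,1}=H^0(X;\mathcal R)$ is $\mathbb Z$-free.

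The Leray sequence shows that $H^1(X)\to H^1(X_\varepsilon)$ is injective, with cokernel contained in $\mathbb ZG\otimes A^{0,1}$. This is hypothesis (3) of Lemma 4.1.

Filter $\mathbf C(X_\varepsilon)$ by the complexes of $G$-modules $C_q=R\Gamma(X;\tau_{\le q}R\varpi_*\mathbb Z)$. Then $C_0=\mathbf C(X)$. The filtration is exhaustive, since $C_q$ computes $H^*(X_\varepsilon)$ in degrees $\le q$. The cone of $C_{q-1}\to C_q$ has cohomology $\mathbb ZG\otimes A^{i,q}$ in degree $i+q$.

Modules induced from the trivial group have no higher homology. So $h^{i+q}$ of this cone is $A^{i,q}$. It vanishes in degrees $\le0$ and is $\mathbb Z$-free in degree $1$. Thus $h^*(X,G)\to h^*(X_\varepsilon,G)$ is tame. By Lemma 4.1, $(X_\varepsilon,L\wr G)$ is an extension that is tame on $h^*$.

The map $(x,(p_g))\mapsto\xi(p_1)$ takes values in a graph, and it determines $x$ to within $\varepsilon$. Iterate the construction to obtain spaces $X^{(n)}$. At stage $n$, choose $\varepsilon$ so small that $\varepsilon$-close points of $X^{(n)}$ have $1/n$-close images in every $X^{(k)}$ with $k\le n$. The limit $X'$ then has maps to finite graphs with arbitrarily small fibres. So $\dim X'\le1$. Tameness follows from (2.1). ∎

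### Killing classes in degree one

**Proposition 4.5.** *Let $(X,G)$ be a system with $\dim X\le1$ and $G\neq1$. Suppose that $h^1(X,G)=K\oplus B$, where $B$ is $\mathbb Z$-free. Then there is an extension $(X',L\wr G)$ that is bijective on $h^j$ for $j\le0$, kills $B$, and embeds $K$ in $h^1(X',L\wr G)$ with $\mathbb Z$-free quotient.*

*Proof.* Since $h^1(X,G)=H^1(X)_G$, a basis of $B$ is represented by maps $u_i:X\to\mathbb T$, $i\in I$. Fix $1\ne t\in G$, and put
$$U=\{(x,v)\in X\times\mathbb T^{I\times G}:\ v_{i,gt}-v_{i,g}=u_i(g^{-1}x)\text{ for all }i,g\}.$$
Let $k\in G$ act by $k(x,v)=(kx,(v_{i,k^{-1}g}))$. This is a torus bundle with module $M=\bigoplus_I\mathbb Z[G/\langle t\rangle]$. A section is obtained by setting $v=0$ on coset representatives. The coordinate functions $v_i=v_{i,1}$ satisfy
$$t\cdot v_i-v_i=u_i .\tag{4.2}$$

By the Künneth formula, there are exact sequences of $G$-modules
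$$0\to H^1(X)\otimes\textstyle\bigwedge^{q-1}M\to H^q(U)\to\bigwedge^qM\to0\qquad(q\ge1).$$
For $q\ge2$, grade both outer terms by the set of cosets that occur in a wedge monomial. Both terms are $\mathbb Z$-free, so Lemma 2.2 gives $\operatorname{pd}H^q(U)\le1$. Put $C=\tau_{\le1}\mathbf C(U)$. By Lemma 2.1, $h^*(C)\to h^*(U,G)$ is tame.

The cone of $\mathbf C(X)\to C$ is $M$, placed in degree $1$. By Shapiro's lemma, $H_p(G;M)$ is $\bigoplus_I\mathbb Z$ for $p=0,1$, and is zero otherwise. So $h^j(X,G)=h^j(C)$ for $j<0$, and there is an exact sequence
$$0\to h^0(X,G)\to h^0(C)\to H_1(G;M)\xrightarrow{\ \partial\ }h^1(X,G)\to h^1(C)\to H_0(G;M).$$
Here $\partial$ is the connecting map of $0\to H^1(X)\to H^1(U)\to M\to0$. By (4.2), it takes the $i$th basis element to $\pm[u_i]$. Thus $\partial$ is injective with image $B$.

It follows that $h^0(X,G)=h^0(C)$, and that $K$ embeds in $h^1(C)$ with $\mathbb Z$-free quotient. Apply Lemma 4.2 to $U$. ∎

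## 5. Encoding the invariant

Let $K_0,K_1$ be countable abelian groups, and let $e\in K_0$. We treat two cases together.

- **Case F.** We are given a nonempty metrizable Choquet simplex $\Delta$ and a homomorphism $\rho:K_0\to\operatorname{Aff}(\Delta)$ with $\rho(e)=1$. Let $(X_0,G)$ be the system of Lemma 3.3. Thus $G=L$ and $M_G(X_0)=\Delta$. Put $r=1$.
- **Case I.** Let $(X_0,G)$ be the system of Lemma 3.2. Put $r=2$.

In both cases $X_0$ and $G$ are acyclic. Also $G$ contains $\Gamma=\mathbb F_r\times\mathbb Z^2$, which has cohomological dimension $3$.

**Proposition 5.1.** *There is a torus bundle $U\to X_0$ such that*

1. *$h^j(U,G)=0$ for $j<0$;*
2. *$(h^0(U,G),[1])\cong(K_0,e)$;*
3. *$h^1(U,G)$ contains $K_1$ with $\mathbb Z$-free quotient;*
4. *in Case F, $r_\mu(k)=\rho(k)(\bar\mu)$ for all $k\in K_0$ and $\mu\in M_G(U)$, where $\bar\mu\in\Delta$ is the image of $\mu$.*

*Proof.* **Step 1: an auxiliary complex.** Let $s_1,\dots,s_r$ be free generators of $\mathbb F_r$. Consider two free $\mathbb Z\mathbb F_r$-modules. The first has basis $p_w$, indexed by all finite words $w$ in the letters $1,\dots,r$. The second has basis $q_w$, indexed by the nonempty words. Place them in degrees $0$ and $1$, with differential
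$$\delta p_w=q_w+\sum_{i=1}^r(s_i-1)q_{wi},\qquad q_\emptyset=0 .$$

Filter this complex by word length. The associated graded map is a direct sum of copies of $c\mapsto(c(s_i-1))_i$. That map is split injective over $\mathbb Z$, because its first component is injective with cokernel $\mathbb Z[\mathbb F_r/\langle s_1\rangle]$. So $\delta$ is injective with $\mathbb Z$-free cokernel.

On coinvariants, $\delta$ is $p_w\mapsto q_w$. Hence the invariant functional that is $1$ on $p_\emptyset$ and $0$ on the other $p_w$ gives a homotopy equivalence from the coinvariant complex to $\mathbb Z$.

Take the tensor product of these complexes for the three factors $\mathbb F_r,\mathbb Z,\mathbb Z$ of $\Gamma$, and induce it to $G$. We obtain a complex $(P,\delta)$ of countable free $\mathbb ZG$-modules in degrees $0,\dots,3$, together with a $G$-map $\eta:P^0\to\mathbb Z$. They have the following properties.

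- **(P1)** Over $\mathbb Z$, the complex $P$ is homotopy equivalent to a free abelian group $J$ placed in degree $3$.
- **(P2)** The map $\eta:P_G\to\mathbb Z$ is a homotopy equivalence.
- **(P3)** In Case I there is a $G$-map $\lambda:P^1\to C(X_0,\mathbb R)$ with $\lambda\delta=\eta$, where integers are regarded as constant functions.

Only (P3) still needs proof. Put $V=C(X_0,\mathbb R)$. The action of $\mathbb F_2$ on $X_0$ is amenable, so it has no invariant probability measure. Hence the map $\mu\mapsto(s_i^{-1}\mu-\mu)_{i=1,2}$ on signed measures is bounded below. Otherwise the total variations of almost invariant unit vectors would cluster at an invariant probability measure. By duality,
$$V=(s_1-1)V+(s_2-1)V .$$
The module $P^0$ has a basis $p_w\otimes b$, where $b$ runs over the basis coming from the last two factors. By induction on the length of $w$, solve
$$\sum_i(s_i-1)\lambda(q_{wi}\otimes b)=\eta(p_w\otimes b)-\lambda(q_w\otimes b).$$
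Put $\lambda=0$ on the other basis elements of $P^1$. This proves (P3).

**Step 2: the module.** Choose countable free resolutions
$$0\to F^{-1}\to F'\to K_0\to0,\qquad 0\to F''\to F^1\to K_1\to0 .$$
With $F^0=F'\oplus F''$, they form a complex $F$ with $H^{-1}(F)=0$, $H^0(F)=K_0$ and $H^1(F)=K_1$. Lift $e$ to $\tilde e\in F'$.

Form $\bar F$ from $F$ by adding a generator $a$ in degree $-1$, with $da=\tilde e$. Let $\epsilon_0:\bar F^{-1}\to\mathbb Z$ be the coefficient of $a$. It embeds $H^{-1}(\bar F)$ in $\mathbb Z$. Put
$$D=\bar F\otimes P,\qquad\epsilon=\epsilon_0\otimes\eta:D^{-1}\to\mathbb Z,\qquad M=D^1/dD^0 .$$
By (P1), $H^j(D)=H^{j-3}(\bar F)\otimes J$. So $D$ is exact in degrees $\le1$, and $H^2(D)$ is $\mathbb Z$-free. Thus $M$ embeds in $D^2$. The quotient $M'=D^2/M$ is an extension of a subgroup of $D^3$ by $H^2(D)$, so it is $\mathbb Z$-free.

We claim that
$$\operatorname{pd}\textstyle\bigwedge^kM\le1\qquad(k\ge2).\tag{5.1}$$
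Consider the Koszul map
$$x_1\wedge\dots\wedge x_k\longmapsto\sum_i(-1)^i\,(x_1\wedge\dots\wedge\widehat{x_i}\wedge\dots\wedge x_k)\otimes(x_i+M).$$
It gives an exact sequence
$$0\to\textstyle\bigwedge^kM\to\bigwedge^kD^2\to\big(\bigwedge^{k-1}D^2\big)\otimes M'\to N\to0$$
in which $N$ is $\mathbb Z$-free. To see this, choose a $\mathbb Z$-basis adapted to a splitting $D^2\cong M\oplus M'$. The wedge monomials outside $\bigwedge^kM$ map to signed sums of pairwise disjoint, nonempty sets of basis elements.

The module $D^2$ is free over $\mathbb ZG$, and $k-1\ge1$. So both middle terms are graded, through their exterior factors, by the nonempty finite subsets of $G$. They are projective, by Lemma 2.2 for the trivial subgroup.

The sequence $M\to D^2\to M'$ is induced from $\Gamma$. So the Koszul map also respects the grading by nonempty finite subsets of $G/\Gamma$. Lemma 2.2 gives $\operatorname{pd}N\le3$. Dimension shifting now proves (5.1).

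**Step 3: the bundle.** We construct a $G$-map
$$\psi:D^0=(F^0\otimes P^0)\oplus(\bar F^{-1}\otimes P^1)\to C(X_0,\mathbb R)\qquad\text{with}\qquad\psi d=\epsilon .\tag{5.2}$$
On $D^{-1}$ the differential is $d(b\otimes p)=db\otimes p-b\otimes\delta p$.

In Case I, let $\psi$ vanish on the first summand. On the second, put $\psi(b\otimes q)=-\epsilon_0(b)\lambda(q)$. Then (5.2) follows from (P3).

In Case F, integration maps $C(X_0,\mathbb R)$ onto $\operatorname{Aff}(\Delta)$. This follows from (Q2), since every continuous affine function on a trace simplex comes from a self-adjoint element. Choose a linear section $\sigma$ with $\sigma(1)=1$. Define $f:F^0\to C(X_0,\mathbb R)$ by $f(y)=\sigma\rho([y])$ on $F'$ and $f=0$ on $F''$. Then $f(db)=\epsilon_0(b)$ for all $b\in\bar F^{-1}$.

Let $\psi$ vanish on the second summand. On the first, put $\psi(y\otimes p)=\eta(p)f(y)$ for $p$ in a $\mathbb ZG$-basis of $P^0$, and extend equivariantly. Then (5.2) holds on a basis, hence everywhere. Moreover,
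$$\int\psi(x)\,d\bar\mu=\int f((1\otimes\eta)x)\,d\bar\mu\qquad(x\in D^0,\ \bar\mu\in\Delta),\tag{5.3}$$
where $\eta$ is taken to be zero in positive degrees.

In both cases define
$$U=\{(z,\chi)\in X_0\times\operatorname{Hom}(D^1,\mathbb T):\ \chi(dx)=\psi(x)(z)\bmod\mathbb Z\ \text{ for all }x\in D^0\},$$
with $g(z,\chi)=(gz,\chi\circ g^{-1})$.

By (5.2) and exactness at $D^0$, the rule $dx\mapsto\psi(x)$ defines a homomorphism $dD^0\to C(X_0,\mathbb R)/\mathbb Z$. The target is divisible, so this homomorphism extends to $D^1$. The extension gives a continuous section of $U\to X_0$. Thus $U$ is a torus bundle with module $M$.

Since $X_0$ is acyclic, $H^k(U)=\bigwedge^kM$ as $G$-modules. By (5.1) and Lemma 2.1, the map $h^*(\tau_{\le1}\mathbf C(U))\to h^*(U,G)$ is tame. So it suffices to prove (1)–(4) for $\tau_{\le1}\mathbf C(U)$.

**Step 4: the computation.** Consider the complex
$$E=\big[\,D^{-1}\xrightarrow{(d,-\epsilon)}D^0\oplus\mathbb Z\xrightarrow{(d,0)}D^1\,\big].$$
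It has $H^{-1}(E)=0$ and $H^1(E)=M$. Also $H^0(E)=\mathbb Z$, generated by $(0,1)$.

Map $E$ to the complex (2.2) for $U$ as follows. In degree $0$, send $(x,n)$ to $\psi(x)+n$. In degree $1$, send $q$ to the function $(z,\chi)\mapsto\chi(q)$. This is a $G$-equivariant chain map, and it is bijective on cohomology. So $E\simeq\tau_{\le1}\mathbf C(U)$.

The modules $D^j$ are free and $G$ is acyclic. So no term of $E$ has higher $G$-homology, and $h^*(E)=H^*(E_G)$.

Let $E'$ be $E$ continued by the terms $D^2,D^3,D^4$. There are chain maps
$$E'_G\longrightarrow\big[\,\bar F^{-1}\xrightarrow{(d,-\epsilon_0)}F^0\oplus\mathbb Z\xrightarrow{(d,0)}F^1\,\big]\longrightarrow F .$$
The first is $1\otimes\eta$ on $D_G$ and the identity on $\mathbb Z$. It is a quasi-isomorphism by (P2). The second kills $a$, sends $(y,n)$ to $y+n\tilde e$, and is the identity on $F^{-1}$ and $F^1$. It is onto, and its kernel is the acyclic complex $\mathbb Za\to\mathbb Z(\tilde e,-1)$.

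Hence $H^j(E_G)=0$ for $j<0$, and $H^0(E_G)=K_0$, with $(0,1)$ corresponding to $e$. The group $H^1(E_G)$ contains $H^1(E'_G)=K_1$, and the quotient embeds in the free abelian group $D^2_G$. This proves (1)–(3).

In Case F, let $(x,n)$ be a degree-zero cocycle of $E_G$. Its class in $K_0$ is $k=[(1\otimes\eta)x+n\tilde e]$. By (5.3),
$$r_\mu(k)=\int\psi(x)\,d\bar\mu+n=\int f\big((1\otimes\eta)x+n\tilde e\big)\,d\bar\mu=\rho(k)(\bar\mu).$$
This proves (4). ∎

## 6. Proof of the theorem

Let $A$ be classifiable. Put $K_i=K_i(A)$ and $e=[1_A]$, and let $\Delta$ be the trace simplex of $A$. If $\Delta\ne\emptyset$, use Case F, with $\rho$ the trace pairing. Otherwise use Case I. Write $(X_0,G_0)$ for the base system. In both cases $M_{G_0}(X_0)=\Delta$.

Apply Proposition 5.1 and then Lemma 4.2. This gives an extension $(X_1,G_1)$ of $(X_0,G_0)$, with $G_1=L\wr G_0$. It satisfies the following conditions for $n=1$.

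- **(a)** $h^j(X_n,G_n)=0$ for $j<0$.
- **(b)** $(h^0(X_n,G_n),[1])=(K_0,e)$ and $M_{G_n}(X_n)=\Delta$. The maps $r_\mu$ give the trace pairing of $A$.
- **(c)** $h^1(X_n,G_n)$ contains $K_1$ with $\mathbb Z$-free quotient.

Given $(X_n,G_n)$, make three successive extensions.

1. Pass to the product system $(X_n\times\Omega^{\mathbb N},G_n\times L)$. By Lemma 4.1, this does not change $h^*$. Its crossed product has the tensor factor $(C(\Omega)\rtimes_r\Pi)^{\otimes\infty}$. Since $C(\Omega)\rtimes_r\Pi$ contains $C(\Omega_0)\rtimes\mathbb Z$ unitally, this crossed product is $\mathcal Z$-stable by (Q4) and (Q5).
2. Apply Proposition 4.4. The new space has dimension at most one, and (a)–(c) still hold.
3. Choose a $\mathbb Z$-free complement of $K_1$ in $h^1$, and kill it by Proposition 4.5.

Call the result $(X_{n+1},G_{n+1})$. It satisfies (a)–(c). The map $h^1(X_n,G_n)\to h^1(X_{n+1},G_{n+1})$ is the identity on $K_1$ and has image $K_1$.

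Let $X=\varprojlim X_n$ and $G=\bigcup G_n$. This is a free, minimal, amenable action on a connected space, and $M_G(X)=\Delta$. The stages produced in (2) are cofinal, so $\dim X\le1$. Equality holds because $X$ is connected and infinite.

By (2.1), conditions (a) and (b) hold for $(X,G)$, and $h^1(X,G)=K_1$. By Proposition 2.3 and (Q2), the algebra $C(X)\rtimes_rG$ has the same K-groups, unit class, trace simplex and pairing as $A$.

This algebra is unital and separable. By (Q2) it is simple and nuclear and satisfies the UCT. It is the inductive limit of the crossed products produced in (1), so it is $\mathcal Z$-stable by (Q5). By (Q1),
$$C(X)\rtimes_rG\cong A .$$

Finally, $G_{n+1}=L\wr\mathcal W(G_n\times L)$ for $n\ge1$. So $G$ depends only on $G_0$, and $G_0$ depends only on whether $A$ has a tracial state. This defines $G_{\rm fin}$ and $G_{\rm inf}$. Both are torsion-free. The group $G_{\rm fin}$ is obtained from $L$ by extensions and increasing unions, so it is elementary amenable. ∎
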